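\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{THE POINTWISE MEAN VALUE PROPERTY FOR THE $p$-LAPLACE EQUATION IN SPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small \textsc{Abstract:}\footnote{AMS classification 35J92, 35B05, 35B65.}
\textsf{In each dimension $N\ge3$ and for every $p>2$ we construct a
$p$-harmonic function that violates the pointwise asymptotic mean value
formula. For $2-\frac1{N+7}\le p<2$ we show that all $p$-harmonic functions
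are of class $C^2$ and obey the formula at every point. The tools are a
perturbation of a planar hodograph solution and a Gaussian frequency estimate.}}

\section{Introduction}

The average of a harmonic function over a ball $B(x,\eps)$ is its value at the
centre, and a continuous function is harmonic as soon as this is true up to an
error $o(\eps^2)$ at every $x$. For the $p$-Laplace equation
$$\dive(|\nabla u|^{p-2}\nabla u)=0,\qquad 1<p<\infty,$$
in a domain $\Omega\subset\R^N$, the average is replaced by
$$\cM_\eps u(x)=\frac{p-2}{p+N}\cdot\frac12
\Bigl(\max_{\overline B(x,\eps)}u+\min_{\overline B(x,\eps)}u\Bigr)
+\frac{N+2}{p+N}\cdot\frac1{|B(x,\eps)|}\int_{B(x,\eps)}u\,dy .$$
Manfredi, Parviainen and Rossi \cite{MPR} characterized the solutions by
\begin{equation}\label{mean}
u(x)=\cM_\eps u(x)+o(\eps^2)\qquad\text{as }\eps\to0,
\end{equation}
understood in the viscosity sense. Our question is whether the solutions
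satisfy \eqref{mean} \emph{pointwise}. Where $\nabla u\neq0$ they are smooth,
and Taylor's formula gives a positive answer. Only the critical points are in
doubt.

The planar case is settled. Lindqvist and Manfredi \cite{LM} obtained the
pointwise formula for $1<p<9.52\ldots$, and Arroyo and Llorente \cite{AL} for
$1<p<\infty$.

For $N\ge3$, Arroyo, Calder and Parviainen \cite{ACP} recently found
counterexamples when $p>2$ is sufficiently close to $2$. With computer
assistance they also covered $2.0000001\le p\le100$ for $4\le N\le10$, the same
range minus a small exceptional interval for $N=3$, and
$2.0000001\le p\le76.5$ for $N\ge10$. Their examples are homogeneous of a degree
less than $2$, so that $\eps^{-2}(\cM_\eps u-u)$ is even unbounded. The
remaining $p>2$ were left open, and we know of no earlier proof of the pointwise
formula for all solutions when $N\ge3$ and $p\ne2$. We settle the whole range
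$p>2$, and we prove the formula in an explicit range below $2$.

\begin{thm}\label{main}
Let $N\ge3$ and $p_N=2-\frac1{N+7}$.
\begin{enumerate}
\item[(i)] Let $p_N\le p<2$. Every $p$-harmonic function in $\Omega\subset\R^N$
belongs to $C^2(\Omega)$, has a vanishing Hessian at its critical points, and
satisfies \eqref{mean} at every $x\in\Omega$. Conversely, a $C^2$ function
satisfying \eqref{mean} everywhere is $p$-harmonic.
\item[(ii)] Let $2<p<\infty$, and define $\mu\in(1,3)$ by
$p-1=\frac{\mu(\mu+1)}{3-\mu}$. There is a $p$-harmonic function $u$ in a
neighbourhood of $0\in\R^N$ such that
$$\lim_{\eps\to0}\frac{\cM_\eps u(0)-u(0)}{\eps^2}
=\frac{4(\mu-1)(15+5\mu+5\mu^2-\mu^3)}
{(p+N)(\mu+1)(8\mu-3-\mu^2)(\mu^2+11)}>0 .$$
\end{enumerate}
\end{thm}

Thus, for $N\ge3$ and $p\ge p_N$, the pointwise formula is valid for all
solutions if and only if $p\le2$. In three dimensions $p_3=1.9$. We have no
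reason to think that $p_N$ is sharp, and the range $1<p<p_N$ remains open. The
converse in (i) is stated only for $C^2$ functions, because $\cM_\eps$ does not
preserve order when $p<2$. Throughout, \emph{$p$-harmonic} means that
$u\in C(\Omega)\cap W^{1,p}_{loc}(\Omega)$ and
$$\int_\Omega|\nabla u|^{p-2}\nabla u\cdot\nabla\phi\,dx=0
\qquad\text{for all }\phi\in C_0^\infty(\Omega).$$

For (ii) we borrow from \cite{LM} the idea of splitting off a symmetric planar
main term $U$, which contributes nothing to $\cM_\eps$. In $\R^3$ the equation
linearized at $U$ has an additional solution, of degree exactly $2$, whose mean
$\cM_\eps$ can be computed in closed form. The work lies in showing that it is
the second term of a true solution, although the linearization degenerates along
a line. We do this by compactness and iteration, as in the theory of small
perturbations \cite{Sa}, with the help of the methods of De Giorgi and Moser.

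For (i) we prove a Liouville theorem by means of a Gaussian frequency, in the
spirit of Poon \cite{P}, and then blow up as in \cite{Si}. The quadratic part of
a solution has been followed through the scales by Lee and Lee \cite{LL} and by
Oh \cite{O}, who obtained gradient H\"older estimates for $p>2$ in a
non-explicit neighbourhood of $2$. In that range Oh also proved that the term of
lowest possible order at a critical point is planar.

\section{Preliminaries}

We write $B_r=B(0,r)$. Constants $c,C>0$ depend only on $p$ and $N$, unless the
context shows otherwise. Besides the solvability of the Dirichlet problem and
the comparison principle, we use two known results. First, $p$-harmonic
functions satisfy
\begin{equation}\label{c1}
\|u\|_{C^{1,\beta_0}(B_1)}\le C\sup_{B_2}|u|
\end{equation}
for some $\beta_0(p,N)>0$, see \cite{D,L}. By Schauder theory they are therefore
smooth where $\nabla u\ne0$, and there
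\begin{equation}\label{nondiv}
\Delta u+(p-2)\,D^2u\,\nu\cdot\nu=0,\qquad \nu=\nabla u/|\nabla u| .
\end{equation}
Second, they belong to $W^{2,2}_{loc}$ when $1<p<2$, see \cite{MW}.

In Sections \ref{s:hodo}--\ref{s:pert} we have $p>2$ and work in $\R^3$, with
points $X=(x,z)$, $x\in\R^2=\mathbb C$. We put $\rho=|x|$ and call $\{\rho=0\}$
the \emph{axis}. A function is \emph{even} if it is even in each of the three
coordinates. With $\mu$ as in Theorem \ref{main}, let
$$q=p-2=\frac{(\mu-1)(\mu+3)}{3-\mu},\qquad k=1+\frac1\mu,\qquad
\gamma=2-k>0,\qquad\alpha=\frac q\mu>0 .$$

\subsection{The main term and the quadratic term, $p>2$}\label{s:hodo}

The main term is the homogeneous planar solution of Krol' and Aronsson, see
\cite{A}. We need it in hodograph coordinates, cf.\ \cite{IM}. For
$\zeta=we^{i\varphi}$ let $U^*(\zeta)=w^{\mu+1}\cos2\varphi$ and
\begin{equation}\label{hodo}
\begin{split}
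x=\nabla U^*(\zeta)&=w^\mu e^{i\varphi}\bigl((\mu+1)\cos2\varphi-2i\sin2\varphi\bigr)\\
&=\tfrac12w^\mu\bigl((\mu+3)e^{-i\varphi}+(\mu-1)e^{3i\varphi}\bigr).
\end{split}
\end{equation}
Introduce the positive functions
\begin{align*}
Q&=(\mu+1)^2\cos^22\varphi+4\sin^22\varphi,\\
j&=4(\mu+1)-Q=(\mu+1)(3-\mu)\cos^22\varphi+4\mu\sin^22\varphi .
\end{align*}
If $x=\rho e^{i\vartheta}$, then $\rho^2=w^{2\mu}Q$ and
$d\vartheta/d\varphi=-j/Q<0$. The second line of \eqref{hodo} shows that the
winding number is $-1$. Hence $\zeta\mapsto x$ is a homeomorphism of the plane.
In the frame $\nu=e^{i\varphi}$, $\nu^\perp=ie^{i\varphi}$ we have
$$D^2U^*=w^{\mu-1}\begin{pmatrix}\mu(\mu+1)\cos2\varphi&-2\mu\sin2\varphi\\
-2\mu\sin2\varphi&(\mu-3)\cos2\varphi\end{pmatrix}.$$
The determinant is $-J$, where $J=\mu jw^{2\mu-2}$, so the inverse map is smooth
for $x\ne0$. Define
$$U(x)=x\cdot\zeta-U^*(\zeta)=\mu w^{\mu+1}\cos2\varphi .$$
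Then $\nabla U=\zeta$, $|\nabla U|=w\asymp\rho^{1/\mu}$ and
$D^2U=(D^2U^*)^{-1}$. With $M=I+q\,\nu\otimes\nu$, the definition of $\mu$ gives
$\tr(MD^2U)=0$, which is \eqref{nondiv}. The function $U$ is even and
homogeneous of degree $k$, and it changes sign when $x$ is rotated by a right
angle. We regard it as a function on $\R^3$. It is $p$-harmonic there, because a
locally bounded field which is divergence free off the axis is divergence free
across it.

The linearized equation is
$$\cL\psi=\dive_x(w^qM\nabla_x\psi)+w^q\psi_{zz}=0 .$$
The operator $\cL$ annihilates the components of $\zeta=\nabla U$. Hence the
chain rule turns its first term into $w^q\tr(D^2U\,M\,D^2U\,D^2_\zeta\psi)$. By
the Cayley--Hamilton theorem $(MD^2U)^2=(p-1)J^{-1}I$, so that
$$D^2U\,M\,D^2U=J^{-1}\bigl(\nu\otimes\nu+(p-1)\nu^\perp\otimes\nu^\perp\bigr).$$
In the variable $t=\log w$, the equation $\cL\psi=0$ off the axis thus reads
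\begin{equation}\label{T}
T\psi=-\mu jw^{2\mu}\psi_{zz},\qquad
T=\partial_t^2+q\partial_t+(p-1)\partial_\varphi^2 .
\end{equation}

The operator $T$ multiplies $w^s\cos m\varphi$ by $s^2+qs-(p-1)m^2$. Denote the
roots of this polynomial by $s_m\ge0$ and $-q-s_m$. At $s=2\mu$ its values for
$m=0$ and $m=4$ are $2\mu P_1/(3-\mu)$ and $-2\mu P_2/(3-\mu)$, where
$$P_1=8\mu-3-\mu^2>0,\qquad P_2=\mu^2+11 .$$
In particular,
\begin{equation}\label{roots}
s_0=0<s_2=\mu+1<2\mu<s_4 .
\end{equation}
Since $2j=(3+6\mu-\mu^2)+(3-2\mu-\mu^2)\cos4\varphi$, the equation
$TV=-2\mu jw^{2\mu}$ is solved by
\begin{equation}\label{V}
\begin{split}
V&=\frac{3-\mu}2\,w^{2\mu}\Bigl(-\frac{3+6\mu-\mu^2}{P_1}
+\frac{3-2\mu-\mu^2}{P_2}\cos4\varphi\Bigr)\\
&=\rho^2\bigl(V_0\chi+V_1(1-\chi)\bigr),
\end{split}
\end{equation}
where $\chi=(\mu+1)^2\cos^22\varphi/Q$ and
\begin{equation}\label{V01}
V_0=-\frac{(3-\mu)(7-\mu)(\mu^2+3)}{(\mu+1)P_1P_2},\qquad
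V_1=-\frac{3(3-\mu)(1+4\mu-\mu^2)}{P_1P_2}.
\end{equation}
Our quadratic term is
$$\Psi(x,z)=z^2+V(x).$$
It is even, homogeneous of degree $2$ and of class $C^1$. By \eqref{T} it solves
$\cL\Psi=0$ off the axis, and hence weakly in $\R^3$.

\subsection{About the linearized equation, $p>2$}

Let $\varrho=\rho+d$ with $0\le d\le1$, and let $f\in W^{1,2}_0(B_1)$, vanishing
near the axis if $d=0$. With $\kappa=1+\frac1{\alpha+1}$ and $C$ independent of
$d$, we have
\begin{equation}\label{sob}
\int\varrho^{\alpha-2}f^2+\Bigl(\int\varrho^{\alpha-1}|f|^{2\kappa}\Bigr)^{1/\kappa}
\le C\int\varrho^\alpha|\nabla f|^2 .
\end{equation}
To bound the first term, integrate
$\dive_x(\varrho^{\alpha-2}x)\ge\min\{2,\alpha\}\varrho^{\alpha-2}$ against
$f^2$. The usual Sobolev inequality for $\varrho^{\alpha/2}f$ then bounds
$(\int\varrho^{3\alpha}f^6)^{1/3}$. H\"older's inequality between these two
integrals, with the power $\frac1{2\alpha+2}$ on the latter, gives the second
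term.

By \eqref{roots} we can fix $\delta_0\in(0,1)$ with $(2+\delta_0)\mu<s_4$.

\begin{lemma}\label{linear}
Let $\psi$ be an even weak solution of $\cL\psi=0$ in $B_1$ minus the axis, with
$|\psi|\le1$. Then $\psi$ extends continuously to $B_{1/2}$, and
$$|\psi-aU-b\Psi-c|\le C_1|X|^{2+\delta_0}\quad\text{in }B_{1/2}$$
for some numbers with $|a|,|b|,|c|\le C_1=C_1(p)$.
\end{lemma}

\begin{proof}
Off the axis the solutions are smooth. Let $f$ be any bounded solution and
$\beta\ge1$. Since $w^q\asymp\rho^\alpha$, the test function
$\eta^2|f|^{2\beta-2}f$ gives
$$\int\rho^\alpha|\nabla(\eta|f|^\beta)|^2\le C\int\rho^\alpha|\nabla\eta|^2|f|^{2\beta}$$
for cutoff functions $\eta$ vanishing near the axis. By \eqref{sob}, the right
side also bounds $(\int\rho^\alpha(\eta|f|^\beta)^{2\kappa})^{1/\kappa}$.
Cutting off the axis at distance $r$ adds only $O(r^\alpha)$ to the right side,
so both estimates hold for all cutoff functions. Moser's iteration yields
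$$\sup_{B_r}f^2+\int_{B_r}\rho^\alpha|\nabla f|^2\le C(r,R)\int_{B_R}\rho^\alpha f^2,
\qquad r<R.$$
The difference quotients of $\psi$ in $z$ are bounded solutions. Using the
estimate first for $\psi$ and then for them, we get an interior bound for
$\psi_z$. By repetition,
\begin{equation}\label{dz}
|\partial_z^i\psi|\le C\quad\text{in $B_{3/4}$ minus the axis},\qquad i\le4 .
\end{equation}

Next we record a planar fact. Let $f(t,\varphi)$ be smooth for $t\le t_0$, even
and $\pi$-periodic in $\varphi$, with $|f|\le1$ and $|Tf|\le w^s$, where $s>0$
differs from $s_2,s_4,\dots$. Then
\begin{equation}\label{fourier}
\Bigl|f-\sum_{m\text{ even},\ s_m<s}c_mw^{s_m}\cos m\varphi\Bigr|\le Cw^s,
\qquad |c_m|\le C,
\end{equation}
with $C=C(p,s,t_0)$. Indeed, the cosine coefficients of $f$ satisfy
$$|(\partial_t-s_m)(\partial_t+q+s_m)f_m|\le2e^{st}.$$
Invert both factors by integrating from $-\infty$, except that the first is
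integrated from $t_0$ when $s_m>s$. This gives a particular solution bounded by
$$\frac{2e^{st}}{|s-s_m|(s+q+s_m)}\le\frac{Ce^{st}}{1+m^2}.$$
What remains of $f_m$ is a bounded solution of the homogeneous equation, hence
equal to $c_me^{s_mt}$ with $|c_m|e^{s_mt_0}\le C$. Since $s_m\asymp m$,
summation gives \eqref{fourier} for $t\le t_0-1$. For the other $t$ it is
trivial.

Fix $t_0$ so that $t\le t_0$ implies $\rho<1/4$. By \eqref{T} and \eqref{dz},
both $T\psi$ and $T\psi_{zz}$ are $O(w^{2\mu})$ for $|z|\le1/2$. Taking $s=\mu$
in \eqref{fourier} we find
$$\psi(x,z)=c(z)+O(\rho),\qquad\psi_{zz}(x,0)=2b+O(\rho).$$
The first relation is uniform in $z$ and proves the continuity. The second gives
$T(\psi(\cdot,0)-bV)=O(w^{3\mu})$. Now \eqref{fourier} with $s=(2+\delta_0)\mu$,
together with \eqref{roots}, yields
$$\psi(x,0)=c+aU+bV+O(\rho^{2+\delta_0}).$$
Finally, $\psi(x,z)=\psi(x,0)+z^2(b+O(\rho))+O(z^4)$ by evenness and \eqref{dz}.
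\end{proof}

\subsection{From the linearization to a solution, $p>2$}\label{s:pert}

Let $\ell=aU+b\Psi+c$ and $0<E\le1$. We call $(u,\ell,E)$ \emph{admissible} if
$u$ is even and $p$-harmonic in $B_1$ and
$$\tfrac12\le a\le2,\qquad|b|^{3/2}\le E,\qquad|u-\ell|\le E\ \text{ in }B_1 .$$
The power $3/2$ allows the error $E$ to be much smaller than $b$, while the
nonlinear effects, of order $b^2$, are smaller still.

\begin{lemma}\label{compact}
If $(u_n,\ell_n,E_n)$ are admissible and $E_n\to0$, then a subsequence of
$\psi_n=(u_n-\ell_n)/E_n$ converges uniformly in $B_{1/4}$ to a function $\psi$
satisfying the assumptions of Lemma \ref{linear}.
\end{lemma}

\begin{proof}
\emph{Structure inequalities.} We mostly suppress $n$. Put $G=\nabla\psi_n$,
$\sigma=E^{2/3}$, $\omega=w+\sigma$ and $\varrho=\rho+\sigma^\mu$. Then
$|b|\le\sigma$ and $\omega\asymp\varrho^{1/\mu}$. The map $\cA(\xi)=|\xi|^q\xi$
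satisfies
\begin{equation}\label{taylor}
|\cA(\xi+\xi')-\cA(\xi)-D\cA(\xi)\xi'|\le C|\xi'|^2(|\xi|+|\xi'|)^{q-1}.
\end{equation}
This is Taylor's formula if $|\xi'|\le|\xi|/2$; otherwise each term is
$O(|\xi'|^{q+1})$. The equations for $u$, $U$ and $\Psi$ show that the field
$$\cF=E^{-1}\bigl(\cA(\nabla u)-\cA(a\nabla U)-bD\cA(a\nabla U)\nabla\Psi\bigr)$$
is divergence free. Write $\cF=\cF_1+\cF_2$ with
$\cF_1=E^{-1}(\cA(\nabla\ell+EG)-\cA(\nabla\ell))$. The right side of
\eqref{taylor} increases with $|\xi'|$, so
\begin{equation}\label{F2}
|\cF_2|\le C\sigma^{1/2}\omega^{q-1}\le C\omega^{q-1/2}.
\end{equation}
With $\omega_*=|\nabla\ell|+E|G|\le C(\omega+E|G|)$, the standard inequalities
for $\cA$ are
$$\cF_1\cdot G\ge c\,\omega_*^q|G|^2,\qquad|\cF_1|\le C\omega_*^q|G| .$$
If $|G|\ge\omega^{-1/2}$, then $\omega_*\ge c\,\omega$. Indeed,
$|\nabla\ell|\ge c\,\omega$ when $w/\sigma$ exceeds a large constant, and
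otherwise $E|G|\ge\sigma^{3/2}\omega^{-1/2}\ge c\,\omega$. If
$|G|<\omega^{-1/2}$, then $\omega^q|G|^2+E^q|G|^p\le2\omega^{q-1}$. In both
cases, by \eqref{F2} and Young's inequality,
\begin{equation}\label{structure}
\begin{split}
\cF\cdot G&\ge c\,(\omega^q|G|^2+E^q|G|^p)-C\omega^{q-1},\\
|\cF|&\le C(\omega^q|G|+E^q|G|^{p-1}+\omega^{q-1/2}).
\end{split}
\end{equation}
So far the bound $|u-\ell|\le E$ has not been used.

Observe that $E\le\omega\le C$ and
$\omega^{q-1}\le C\varrho^{\alpha-1}\le C/\rho$, and that $1/\rho$ is
integrable. Let $\mathfrak m_n$ be the measure $\varrho^{\alpha-1}dX$. Test
$\dive\cF=0$ with $\eta^p(\psi_n-l)_+$, where $|l|\le2$ and $0\le\eta\le1$ is a
cutoff function. By \eqref{structure} and Young's inequality,
\begin{equation}\label{cacc}
\int_{\{\psi_n>l\}}\!\!\eta^p\bigl(\varrho^\alpha|G|^2+E^q|G|^p\bigr)
\le C\bigl(1+\|\nabla\eta\|_\infty^p\bigr)\,
\mathfrak m_n\bigl(\{\psi_n>l\}\cap\supp\eta\bigr).
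\end{equation}
The same holds for $-\psi_n$.

\emph{The limit equation.} Take $l=-2$. On compact subsets of $B_1$ off the
axis, $\int|G|^2$ and $E^q\int|G|^p$ stay bounded. Along a subsequence $a_n$
converges, and $\psi_n\to\psi$ almost everywhere and weakly in $W^{1,2}_{loc}$
off the axis. On such compact sets $\cF_2\to0$ uniformly by \eqref{F2}, and
\eqref{taylor} gives, for large $n$,
$$\int|\cF_1-D\cA(\nabla\ell)G|\le C\int\bigl(E|G|^2+E^q|G|^{p-1}\bigr)
\le C(E+E^{q/p})\to0 .$$
Hence $\cL\psi=0$ off the axis. By Lemma \ref{linear}, $\psi$ is continuous in
$B_{1/2}$.

\emph{Uniform convergence.} Fix $X_0\in\overline B_{1/4}$ and $0<\lambda<1/2$.
Choose $r<1/8$ so that $|\psi-\psi(X_0)|<\lambda$ in $B(X_0,2r)$, and set
$$l_i=\psi(X_0)+\lambda(2-2^{-i}),\qquad
Y_i=\mathfrak m_n\bigl(\{\psi_n>l_i\}\cap B(X_0,r+2^{-i}r)\bigr).$$
Apply \eqref{sob} to $\eta^{p/2}(\psi_n-l_i)_+$, where $\eta$ is a cutoff
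between two consecutive balls, and use \eqref{cacc}. This gives
$Y_{i+1}\le C^{i+1}Y_i^\kappa$ with $C=C(p,r,\lambda)$. By dominated
convergence, $Y_0\to0$ as $n\to\infty$. Since $\kappa>1$, for each large $n$ we
get $Y_i\to0$ as $i\to\infty$, that is, $\psi_n\le\psi(X_0)+2\lambda$ in
$B(X_0,r)$. Arguing likewise with $-\psi_n$, we obtain
$|\psi_n-\psi|\le3\lambda$ in $B(X_0,r)$ for large $n$. Finitely many such balls
cover $\overline B_{1/4}$.
\end{proof}

\begin{prop}\label{exist}
For every $p>2$ there are $\delta>0$ and a $p$-harmonic function $u$ near
$0\in\R^3$ with
$$\boxed{\,u(x,z)=U(x)+z^2+V(x)+O(|X|^{2+\delta}).\,}$$
\end{prop}

\begin{proof}
Fix $0<\delta<\min\{\delta_0,\gamma/2\}$, and then $\theta\in(0,1/4)$ with
$C_1\theta^{\delta_0}\le\theta^\delta/2$. Arguing by contradiction, we get from
Lemmas \ref{linear} and \ref{compact} a number $E_0>0$ with the following
property.
\begin{itemize}
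\item[$(*)$] If $(u,\ell,E)$ is admissible and $E\le E_0$, then
$|u-\ell'|\le\theta^{2+\delta}E$ in $B_\theta$ for some
$\ell'=a'U+b'\Psi+c'$ whose coefficients differ from those of $\ell$ by at most
$C_1E$.
\end{itemize}

To start the iteration, let $u_b$ be the $p$-harmonic function in $B_1$ with
boundary values $\ell=U+b\Psi$, where $0<b<1$. It is even by uniqueness. Use
\eqref{structure} with $E=b^{3/2}$ and test with $u_b-\ell\in W_0^{1,p}(B_1)$.
Together with \eqref{sob} this gives
$$\int_{B_1}\rho^\alpha(u_b-\ell)^2\le Cb^3,$$
so $(u_b-\ell)/b\to0$ in measure as $b\to0$. Comparison with $U\pm Cb$ shows
that $(u_b,\ell,C'b)$ is admissible for a fixed $C'$ and small $b$. By Lemma
\ref{compact}, therefore, $\sup_{B_{1/4}}|u_b-\ell|=o(b)$.

Pass to $4^ku_b(X/4)$ and rename $4^{-\gamma}b$ as $b$. We obtain even
$p$-harmonic functions $u$ with $|u-U-b\Psi|\le E$ in $B_1$, where $E=o(b)$. We
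may enlarge $E$ so that $E\ge(2b)^{3/2}$ and still $E=o(b)$. Fix $b<1$ so small
that
$$E\le E_0,\qquad \frac{C_1E}{1-\theta^\delta}\le\frac b2 .$$

Starting from $\ell_0=U+b\Psi$, we construct $\ell_i=a_iU+b_i\Psi+c_i$ such that
$|u-\ell_i|\le E\theta^{i(2+\delta)}$ in $B_{\theta^i}$ and
$$\max\bigl\{\theta^{ik}|a_{i+1}-a_i|,\ \theta^{2i}|b_{i+1}-b_i|,\
|c_{i+1}-c_i|\bigr\}\le C_1E\theta^{i(2+\delta)}.$$
Suppose that $\ell_0,\dots,\ell_i$ have been found. Then $|a_i-1|\le1/2$ and
$|b_i-b|\le b/2$. The functions $\theta^{-ik}u(\theta^iX)$ and
$\theta^{-ik}\ell_i(\theta^iX)$ differ by at most $E\theta^{i(\gamma+\delta)}$
in $B_1$, and the coefficient of $\Psi$ in the latter is $\theta^{i\gamma}b_i$.
Since $\delta<\gamma/2$,
$$(\theta^{i\gamma}b_i)^{3/2}\le E\theta^{i(\gamma+\delta)}.$$
So $(*)$ applies and produces $\ell_{i+1}$.

Summing the geometric series, we get
$u=a_\infty U+b_\infty\Psi+c_\infty+O(|X|^{2+\delta})$ with $a_\infty\ge1/2$ and
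$b_\infty\ge b/2>0$. Subtract $c_\infty$. Since $k\ne2$, a dilation and a
multiplication by a constant make the other two coefficients equal to $1$.
\end{proof}

\subsection{The decay at a critical point, $p<2$}

We return to $\R^N$, $N\ge3$, and assume that
$$0<\tau=2-p\le\frac1{N+7}\le\frac1{10},\qquad0<\delta<\frac{\tau^2}{100}.$$
Matrices carry the Frobenius norm. On the critical set we let $\nu$ be a fixed
unit vector. Since $u\in W^{2,2}_{loc}$, we have $D^2u=0$ almost everywhere on
that set, and so \eqref{nondiv} holds almost everywhere. In particular
$|\Delta u|\le\tau|D^2u|$, and integration by parts gives
\begin{equation}\label{w22}
\int_{B_R}|D^2u|^2\le CR^{-2}\int_{B_{2R}}|\nabla u|^2 .
\end{equation}

\begin{lemma}\label{liouville}
If $u$ is $p$-harmonic in $\R^N$, $\nabla u(0)=0$ and
$|u(x)|\le C(1+|x|)^{2+\delta}$, then $u$ is constant.
\end{lemma}

\begin{proof}
\emph{Gaussian identities.} By \eqref{c1},
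$|\nabla u(x)|\le C(1+|x|)^{1+\delta}$. Let $\av{\cdot}$ and $\|\cdot\|$ be the
mean and the $L^2$ norm for the standard Gaussian measure in $y\in\R^N$. Recall
that $\av{y\cdot f}=\av{\dive f}$ for vector fields $f$. For $s\in\R$ put
\begin{gather*}
v(y)=e^{-s}u(e^sy),\qquad\xi=\nabla v,\qquad H=D^2v,\qquad h=H\nu\cdot\nu,\\
m=\av{\xi},\qquad W=\|\xi-m\|^2,\qquad A=\av{H},\qquad R=H-A,
\end{gather*}
where $\nu$ is now the direction of $\xi$. Thus $\Delta v=\tau h$. By
\eqref{w22}, $v$ lies in the Gaussian Sobolev space $W^{2,2}$, in which
polynomials are dense. Suppose that $u$ is not constant. Then $W>0$ for all $s$.

Let $\cN=y\cdot\nabla-\Delta$, and let $v=\sum v_i$ be the Hermite expansion, so
that $\cN v_i=iv_i$ and $v_1=m\cdot y$. We have $W=\sum_{i\ge2}i\|v_i\|^2$,
$\|H\|^2=\sum i(i-1)\|v_i\|^2$ and $|A|^2=2\|v_2\|^2$. With
$$F=\cN v-m\cdot y,\qquad Z=\sum_{i\ge3}i(i-2)\|v_i\|^2,$$
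it follows that
\begin{equation}\label{hermite}
\begin{gathered}
\|H\|^2=W+Z,\qquad\|F\|^2=2W+Z,\\
\|R\|^2\le2Z,\qquad W-Z\le|A|^2\le W.
\end{gathered}
\end{equation}
The quantities $m$ and $W$ are smooth in $s$, as one sees by moving the dilation
onto the Gaussian. We have $\partial_s\xi=Hy$. The identities
$\av{Hy}=\av{y\Delta v}$ and $\av{\xi\cdot Hy}=\|H\|^2+\av{\Delta v\,\cN v}$
hold for polynomials by integration by parts, and for $v$ by density. Hence
\begin{equation}\label{deriv}
m'=\tau\av{hy},\qquad\tfrac12W'=W+Z+\tau\av{hF}.
\end{equation}

\emph{The linear part is small.} Since $\|h\|\le\|H\|$ and
$\|F\|\le\sqrt2\,\|H\|$,
\begin{equation}\label{crude}
\tfrac12W'\ge(1-\sqrt2\,\tau)\|H\|^2\ge0.858\,\|H\|^2 .
\end{equation}
Therefore $|m'|\le\tau\|H\|\le\tau\|H\|^2/\sqrt W\le\tau(\sqrt W)'/0.858$. Both
$m$ and $W$ tend to $0$ as $s\to-\infty$, because $\nabla u(0)=0$. Thus
\begin{equation}\label{m}
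|m|\le1.166\,\tau\sqrt W .
\end{equation}

\emph{The frequency bound.} We claim that
\begin{equation}\label{freq}
\tfrac12W'>\bigl(1+\tfrac{\tau^2}{100}\bigr)W\qquad\text{for all }s .
\end{equation}
This will finish the proof, since $W\le Ce^{2(1+\delta)s}$ for $s\ge0$.

Suppose that \eqref{freq} fails at some $s$, and multiply $u$ by a constant so
that $W=1$ there. By \eqref{crude} and \eqref{hermite}, $\|H\|^2\le1.17$ and
$\|F\|^2\le2.17$. By \eqref{deriv},
\begin{equation}\label{contra}
Z/\tau+\av{hF}\le0.01\,\tau .
\end{equation}
Decompose
$$A\nu=g\nu+\beta,\qquad R\nu=\tilde g\nu+\tilde\beta,
\qquad\beta,\tilde\beta\perp\nu .$$
Then $h=g+\tilde g$. Since $R$ is symmetric,
\begin{equation}\label{R}
\|\tilde g\|^2+2\|\tilde\beta\|^2\le\|R\|^2\le2Z .
\end{equation}
The field $g\xi=(A\xi\cdot\xi)\xi/|\xi|^2$ is a Lipschitz function of $\xi$, and
$$\dive(g\xi)=g\Delta v+2\beta\cdot H\nu .$$
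On $\{\xi=0\}$ both sides vanish almost everywhere. Taking means we obtain the
identity on which the proof rests:
\begin{equation}\label{K}
K:=\av{g\,\cN v}=2\av{\beta\cdot(\beta+\tilde\beta)}.
\end{equation}

We first bound $\|\beta\|$ from above. We have
$\av{hF}=K-\av{g\,m\cdot y}+\av{\tilde gF}$. The values of $g$ lie between the
extreme eigenvalues of $A$, in an interval of length at most
$\sqrt2\,|A|\le\sqrt2$. Subtracting its midpoint and using \eqref{m}, we get
$$|\av{g\,m\cdot y}|\le\av{|m\cdot y|}/\sqrt2=|m|/\sqrt\pi\le0.66\,\tau .$$
Now \eqref{contra} gives
\begin{equation}\label{Kb}
K\le0.67\,\tau+\sqrt{2.17}\,\|\tilde g\|-Z/\tau .
\end{equation}
We use this twice, with \eqref{R} and the inequality $\sqrt{2Za}-Z/b\le ab/2$
for $a,b>0$. First,
\begin{equation}\label{KZ}
K+Z\le0.67\,\tau+\frac{2.17\,\tau}{2(1-\tau)}\le1.88\,\tau .
\end{equation}
Second, $2\|\beta\|^2\le K+2\|\beta\|\|\tilde\beta\|$ by \eqref{K}, and so
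Cauchy's inequality gives
\begin{align*}
2\|\beta\|^2&\le0.67\,\tau+\sqrt{2Z(2.17+2\|\beta\|^2)}-Z/\tau\\
&\le1.755\,\tau+\tau\|\beta\|^2 .
\end{align*}
Hence
\begin{equation}\label{upper}
\|\beta\|^2\le0.93\,\tau .
\end{equation}

Next we bound $\|\beta\|$ from below. Since $A\xi=g\xi+|\xi|\beta$,
$$|A|^2=\av{\dive(A\xi)}=\av{y\cdot A\xi}
=\av{|\xi|\,y\cdot\beta}+K+\tau\av{gh}.$$
Here $|\av{gh}|\le\|H\|\le1.09$ and $|A|^2\ge1-Z$. With
$S=\av{|y|^2|\xi|^2}$, inequality \eqref{KZ} gives
\begin{equation}\label{lower}
1-3\tau\le\|\beta\|\sqrt S .
\end{equation}
One more integration by parts, with \eqref{m} and $|m'|\le1.09\,\tau$, shows
that
\begin{align*}
S&=N\|\xi\|^2+2\av{\xi\cdot Hy}=N(1+|m|^2)+W'+2m\cdot m'\\
&\le N+2+(1.37N+2.6)\tau^2\le N+2.1 .
\end{align*}
Since $N\tau\le1-7\tau$, we conclude from \eqref{upper} and \eqref{lower} that
$$(1-3\tau)^2\le0.93\,(1-4.9\,\tau),\qquad\text{that is,}\qquad
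9\tau^2-1.443\,\tau+0.07\le0 .$$
This is impossible, because $1.443^2<2.1<4\cdot9\cdot0.07$. So \eqref{freq}
holds.
\end{proof}

\begin{prop}\label{decay}
Let $p_N\le p<2$. If $u$ is $p$-harmonic in $B_2$ and $|u|\le1$, then
\begin{equation}\label{dec}
\max_{\overline B_r}|u-u(0)|\le C\bigl(r^{2+\delta}+r|\nabla u(0)|\bigr),
\qquad0<r\le1,
\end{equation}
with $C=C(p,N,\delta)$. Every $p$-harmonic function is of class $C^2$, and
$D^2u=0$ wherever $\nabla u=0$.
\end{prop}

\begin{proof}
Suppose that \eqref{dec} fails for $u_n$ at the radius $t_n$, with $C=n$. Let
$r_n$ maximize the quotient of the two sides over $[t_n,1]$. Then $r_n\to0$.
The functions
$$v_n(x)=\frac{u_n(r_nx)-u_n(0)}{\max_{\overline B_{r_n}}|u_n-u_n(0)|}$$
satisfy $v_n(0)=0$, $|\nabla v_n(0)|\le1/n$, $\max_{\overline B_1}|v_n|=1$, and
$|v_n(x)|\le|x|^{2+\delta}$ for $1\le|x|\le1/r_n$. By \eqref{c1} a subsequence
converges in $C^1_{loc}(\R^N)$. The limit contradicts Lemma \ref{liouville}.

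Now let $u$ be $p$-harmonic in $\Omega$. After scaling, \eqref{dec} holds for
small $r$ around every point $x_0$, with locally uniform constants. If
$\nabla u(x_0)=0$, then $\nabla u(x)=O(|x-x_0|^{1+\delta})$ by \eqref{c1}, so
$D^2u(x_0)$ exists and vanishes. If $r=|\nabla u(x_0)|^{1/(1+\delta)}$ is
positive and small, then $r^{-2-\delta}(u(x_0+ry)-u(x_0))$ is uniformly bounded
in $B_1$ and has a gradient of length $1$ at $y=0$. By \eqref{c1} its gradient
has length at least $1/2$ in a ball of fixed radius. The Schauder estimates for
\eqref{nondiv} then give
$$|D^2u(x_0)|\le Cr^\delta=C|\nabla u(x_0)|^{\delta/(1+\delta)}.$$
Hence $D^2u$ is continuous also at the critical points.
\end{proof}

\section{Verification and Failure of the Mean Value Formula}

If $f$ and $g$ are continuous on $\overline B_1$, then
\begin{equation}\label{max}
\max(f+tg)=\max f+t\max_{\{f=\max f\}}g+o(t)\qquad\text{as }t\downarrow0,
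\end{equation}
because the maximum points of $f+tg$ accumulate only at maximum points of $f$.
The same is true for minima.

\paragraph{The case $p_N\le p<2$.}
Let $u$ be any $C^2$ function. If $\nabla u(x)\ne0$, then Taylor's formula and
\eqref{max}, with $f(y)=\nabla u(x)\cdot y$, give
\begin{equation}\label{smooth}
\cM_\eps u(x)-u(x)
=\frac{\Delta u+(p-2)D^2u\,\nu\cdot\nu}{2(p+N)}\,\eps^2+o(\eps^2).
\end{equation}
For a $p$-harmonic function the coefficient of $\eps^2$ vanishes by
\eqref{nondiv}. At a critical point of such a function, Proposition \ref{decay}
shows that the maximum, the minimum and the average all differ from $u(x)$ by
$O(\eps^{2+\delta})$. Thus \eqref{mean} holds everywhere.

Conversely, if $u\in C^2$ satisfies \eqref{mean}, then by \eqref{smooth} it
solves \eqref{nondiv} wherever $\nabla u\ne0$. So it is a viscosity solution in
the sense of \cite{JLM}, where only test functions with nonvanishing gradient at
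the touching point are used. By the main theorem of that paper, such solutions
are $p$-harmonic. This proves (i).

\paragraph{The case $p>2$.}
Regard the function $u$ of Proposition \ref{exist} as a function of $N$
variables. It is still $p$-harmonic, $u(0)=0$, and
$$u(\eps y)=\eps^k\bigl(U(y)+\eps^\gamma\Psi(y)\bigr)+o(\eps^2)
\qquad\text{uniformly for }|y|\le1 .$$
By homogeneity, $U$ attains its extrema over $\overline B_1\subset\R^N$ only on
the unit circle of the $x$-plane, at points where $\nabla U$ is parallel to $x$.
By \eqref{hodo} we have $\sin2\varphi=0$ at these points, and so $\Psi=V_0$ at
all of them. Since $\max U=-\min U$, formula \eqref{max} yields
$$\frac12\Bigl(\max_{\overline B_\eps}u+\min_{\overline B_\eps}u\Bigr)
=V_0\,\eps^2+o(\eps^2).$$

Over $B_1\subset\R^N$, the functions $U$, $z^2$ and $\rho^2$ have the averages
$0$, $\frac1{N+2}$ and $\frac2{N+2}$. To average $V$ we use
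$|d\vartheta/d\varphi|=4(\mu+1)/Q-1$ and the elementary integrals
$$\frac1{2\pi}\int_0^{2\pi}\frac{\cos^22\varphi}{Q}\,d\varphi
=\frac1{(\mu+1)(\mu+3)},\quad
\frac1{2\pi}\int_0^{2\pi}\frac{\cos^22\varphi}{Q^2}\,d\varphi
=\frac1{4(\mu+1)^3}.$$
They give
$$\frac1{2\pi}\int_0^{2\pi}\chi\,d\vartheta=1-\frac{\mu+1}{\mu+3}=\frac2{\mu+3}.$$
By \eqref{V}, therefore,
$(p+N)\cM_\eps u(0)=\mathcal D\,\eps^2+o(\eps^2)$ with
$$\mathcal D=qV_0+1+\frac{4V_0+2(\mu+1)V_1}{\mu+3}.$$
Inserting \eqref{V01} and the value of $q$, we find
\begin{align*}
(\mu+1)(\mu+3)P_1P_2\,\mathcal D
&=(\mu+1)(\mu+3)P_1P_2\\
&\quad-(7-\mu)(\mu^2+3)(\mu^3+5\mu^2-\mu+3)\\
&\quad-6(\mu+1)^2(3-\mu)(1+4\mu-\mu^2)\\
&=-4\mu^5+12\mu^4+72\mu^3+40\mu^2+60\mu-180\\
&=4(\mu-1)(\mu+3)(15+5\mu+5\mu^2-\mu^3).
\end{align*}
This is positive for $1<\mu<3$, and it gives the limit stated in (ii). The proof
of Theorem \ref{main} is complete.

\end{document}
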